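\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Energy-critical waves with nonnegative potential]{Scattering for Energy-critical Wave Equations with a General Nonnegative Potential in Dimensions Three, Four and Five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the wave equation $u_{tt}-\Delta u+\nabla W(u)=0$ in dimensions $d=3,4,5$, where $u$ is scalar or vector valued and $W$ is a nonnegative potential of energy-critical size. We prove that every finite energy solution is global and scatters, with a space-time bound in terms of its energy. No symmetry is assumed, and $W$ need not be homogeneous or monotone, or satisfy any sign condition of Morawetz type. In place of a Morawetz estimate we use unique continuation from infinity in the exterior of a light cone.
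\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\in\{3,4,5\}$ and $p=\frac{d+2}{d-2}$. This paper concerns the Cauchy problem
\begin{align*}
\textrm{(NLW)}\quad\left\lbrace\begin{array}{l}u_{tt}-\Delta u+f(u)=0,\qquad f=\nabla W,\\
(u,u_t)|_{t=0}\in\HH:=\dot H^1(\R^d)\times L^2(\R^d),\end{array}\right.
\end{align*}
for $u:I\times\R^d\to\R^m$. We fix $m\geq1$ and $A>0$, and let $\WW$ be the class of $W\in C^2(\R^m)$ such that
\begin{equation}\label{class}
\begin{gathered}
W\geq0,\qquad W(0)=0,\qquad D^2W(0)=0,\\
|D^2W(a)-D^2W(b)|\leq A(|a|+|b|)^{p-2}|a-b|.
\end{gathered}
\end{equation}
Thus $|D^kW(a)|\lesssim|a|^{p+1-k}$ for $k\leq2$. Examples, for suitable $A$, are
\[
|a|^{p+1},\qquad |a|^{p+1}\sin^2(\log|a|),\qquad |a|^{p+1}e^{-|a|^2}.
\]

A single equation of this type usually has no scaling symmetry, but the family does. If $u$ solves (NLW), then $\lambda^{(d-2)/2}u(\lambda t,\lambda x)$ solves it with the potential
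\[
W^\lambda(a)=\lambda^dW(\lambda^{-(d-2)/2}a).
\]
The class $\WW$ is invariant under $W\mapsto W^\lambda$ and is compact in $C^2_{\rm loc}$. The scaling preserves the conserved {\it energy}
\[
E(u)=\int_{\R^d}e(t,x)\,dx,\qquad e=\tfrac12|u_t|^2+\tfrac12|\nabla u|^2+W(u).
\]

Write $u[t]=(u(t),u_t(t))$ and $S(I)=L^p_tL^{2p}_x(I\times\R^d)$. By a {\it solution} we mean a function with $u[\cdot]\in C(I;\HH)$ which lies in $S(J)$ for all compact $J\subset I$ and satisfies the equation in Duhamel form. Our main result is the following.

\begin{theorem}\label{main}
Let $d\in\{3,4,5\}$ and $W\in\WW$. For all initial data in $\HH$ the solution of (NLW) is global, and
\[
\|u\|_{S(\R)}\leq C(d,m,A,E(u)).
\]
Moreover, there are free waves $u^\pm$ such that $\|u[t]-u^\pm[t]\|_{\HH}\to0$ as $t\to\pm\infty$.
\end{theorem}

Since the bound is uniform, lower order terms can be added if one asks only for global existence.

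\begin{corollary}\label{cor}
Let $d\in\{3,4,5\}$, and let $W\in C^3(\R^m)$ satisfy $\nabla W(0)=0$, $W(a)\geq-C(1+|a|^2)$ and $|D^3W(a)|\leq C(1+|a|)^{p-2}$. Then every solution with data in $H^1\times L^2$ is global.
\end{corollary}

For the pure power $W=\frac1{p+1}|u|^{p+1}$, Theorem \ref{main} is classical. Global existence is due to Rauch \cite{Ra} for small energy, Struwe \cite{St} for radial data, and Grillakis \cite{Gr1,Gr2}, Shatah and Struwe \cite{SS1,SS2} and Kapitanski \cite{Ka} in general. Scattering and space-time bounds were obtained by Bahouri and Shatah \cite{BS}, Bahouri and G\'erard \cite{BG}, Nakanishi \cite{Na} and Tao \cite{T1}.

The large data arguments use more than the positivity of the energy. They rest on the dilation identity and on the identity of Morawetz \cite{Mo}, in which the nonlinearity appears through
\begin{equation}\label{signs}
(d-1)\,u\cdot f(u)-2(d+1)W(u)\qquad\textrm{and}\qquad u\cdot f(u)-2W(u).
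\end{equation}
The extensions to other potentials that we know of in the literature assume a favorable sign for such a quantity; see for instance \cite{So}. For the second example above, both quantities in \eqref{signs} change sign at arbitrarily large and arbitrarily small amplitudes. For the third, global existence is elementary, but neither identity excludes localized oscillating solutions. Theorem \ref{main} shows that no sign condition of this kind is needed.

The other structural hypotheses cannot simply be dropped. Without $W\geq0$ there can be stationary solutions. If a mass term is allowed, there are nonnegative potentials with standing waves \cite{Co}. For nonnegative potentials of supercritical growth, smooth solutions can blow up: see Tao \cite{T2} for systems, and Shao, Wei and Zhang \cite{SWZ} and Cadiot, Ionescu and Palasek \cite{CIP} for scalar equations. We do not treat $d\geq6$, and our proof gives no explicit value for the constant in Theorem \ref{main}.

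\subsection{Outline of the proof of Theorem \ref{main}}

We apply the concentration-compactness method of Kenig and Merle \cite{KM} to the whole class $\WW$ at once. For a nonzero solution, define the {\it scale} $\lambda(t)>0$ by
\[
\|e^{-\lambda(t)|\nabla|}u[t]\|_\HH=\tfrac12\|u[t]\|_\HH.
\]
It depends continuously on $u[t]\in\HH\setminus\{0\}$ and transforms like a length.

\begin{definition}[Almost periodicity]
A nonzero solution with maximal interval of existence $I$ is almost periodic if there is $x:I\to\R^d$ such that the functions
\begin{equation}\label{normal}
(t',y)\mapsto\lambda(t)^{(d-2)/2}u\big(t+\lambda(t)t',\,x(t)+\lambda(t)y\big),\qquad t\in I,
\end{equation}
have Cauchy data at $t'=0$ in a compact subset of $\HH$.
\end{definition}

\begin{theorem}[Reduction to two scenarios]\label{reduction}
If Theorem \ref{main} fails, then for some $W\in\WW$ there is an almost periodic solution of one of the following kinds:
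\begin{itemize}
\item (finite time blow-up solution) $I\neq\R$;
\item (global solution of bounded scale) $I=\R$ and $\lambda(t)\leq1$ for all $t$.
\end{itemize}
\end{theorem}

The task is to exclude these solutions without a monotonicity formula. The closest rigidity result is that of Duyckaerts, Kenig and Merle \cite{DKM}. For the focusing pure power they show that almost periodic solutions are traveling waves, under a nondegeneracy assumption. Their proof starts from a virial identity which is special to that nonlinearity. We proceed in three steps.

\begin{itemize}
\item {\it Subluminality.} The center $x(t)$ moves more slowly than light. As a result, every light ray stays away from the small scales of the solution in at least one time direction. Subluminality was established for supercritical equations by Killip and Visan \cite{KV} when $d=3$ and by Bulut \cite{B2} when $d=5$. Here it follows from the motion of the center of energy, a device also used in \cite{KM}.

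\item {\it Regularity and decay.} An almost periodic solution equals its Duhamel integral toward either end of $I$. As in \cite{KV,B2}, we combine the two formulas with a localization in space. We do so by choosing the time direction separately for each direction of propagation, in the manner of Enss \cite{En}. This shows that $u$ is locally bounded and, in the second scenario, decays at a power rate. The first gain of regularity comes from the energy flux through cones, an idea going back to \cite{Ra}.

\item {\it Unique continuation from infinity.} Outside a light cone, a solution of the linearized equation with some decay either has a homogeneous leading term or decays to infinite order. In the latter case it vanishes. We exclude the leading term for all first derivatives of $u$ in the first scenario, and for the derivative along the mean motion in the second. A solution of the second kind is then a traveling wave, which Derrick's identity \cite{De} rules out. Carleman estimates with weights depending on $|x|^2-t^2$ are due to Alexakis, Schlue and Shao \cite{ASS} and Alexakis and Shao \cite{AS}. For expansions of waves by the Mellin transform see Baskin, Vasy and Wunsch \cite{BVW}. We prove the version that we need.
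\end{itemize}

\subsection*{Outline of the paper}
Section \ref{s2} collects the local theory and the basic properties of almost periodic solutions. Subluminality is proved in Section \ref{s3}, regularity in Section \ref{s4}, and decay in Section \ref{s5}. Section \ref{s6} excludes the two scenarios. The unique continuation lemma is proved in Appendix \ref{appA}, and Theorem \ref{reduction} in Appendix \ref{appB}.

\section{Preliminaries}\label{s2}

\subsection{Notation}
We write $z=(t,x)$, $\jp z=(1+|z|^2)^{1/2}$, $\partial=(\partial_t,\nabla)$, $\Box=\partial_t^2-\Delta$, $F=f(u)$, and $\Delta_hg(x)=g(x+h)-g(x)$. The ball of radius $r$ about $0$ is $B_r$, and $\phi$ is a smooth cutoff with values in $[0,1]$, equal to $1$ on $B_1$ and supported in $B_2$. For $M\in2^\Z$, $P_M$ is the usual Littlewood--Paley projection in $x$. For a space-time set $Q$, $\|u\|_{S(Q)}$ means $\|1_Qu\|_{S(\R)}$. Once an almost periodic solution has been fixed, implicit constants may depend on it.

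\subsection{Strichartz estimates and local theory}
We use the following estimates \cite{GV,KT}. For $t_0\in J$,
\begin{equation}\label{str}
\|u\|_{S(J)}+\|\partial u\|_{L^\infty_tL^2_x}\lesssim\|u[t_0]\|_\HH+\|\Box u\|_{L^1_tL^2_x(J\times\R^d)}.
\end{equation}
If $V$ is a free wave, $2<q,r<\infty$ and $\frac1q+\frac{d-1}{2r}<\frac{d-1}4$, then
\begin{equation}\label{str2}
\|P_MV\|_{L^q_tL^r_x}\lesssim M^{\frac d2-1-\frac1q-\frac dr}\|V[0]\|_\HH.
\end{equation}
The pair $(p,2p)$ satisfies these strict inequalities.

Since $|f(a)-f(b)|\lesssim(|a|+|b|)^{p-1}|a-b|$, the usual contraction argument based on \eqref{str} gives the following facts, uniformly in $W\in\WW$.
\begin{itemize}
\item Data in $\HH$ determine a unique maximal solution, which obeys finite speed of propagation. If its $S$ norm is finite near an endpoint of $I$, that endpoint is infinite and the solution scatters there. Every finite energy free wave is the scattering state of a solution near $t=+\infty$, and likewise near $t=-\infty$.
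\item (Small data) If the free evolution of the data has small $S(J)$ norm $\eta$, the solution exists on $J$ and $\|u\|_{S(J)}\leq2\eta$.
\item (Stability) Let $u,\tilde u$ solve the equation on $J$ up to errors of size $\epsilon$ in $L^1_tL^2_x$, with data at distance at most $\epsilon$. If $\|\tilde u\|_{S(J)}\leq L$ and $\epsilon\leq\epsilon(L)$, then $u-\tilde u$ has size $O_L(\epsilon)$ in the norms on the left of \eqref{str}.
\end{itemize}
If $W_n\to W$ in $\WW$ and $u\in S(J)$, then $\nabla W_n(u)\to\nabla W(u)$ in $L^1_tL^2_x$ by dominated convergence. Hence solutions depend continuously on both $W$ and the data, on any interval where the limiting solution has finite $S$ norm.

With $j=-u_t\cdot\nabla u$ we have, in the sense of distributions,
\begin{equation}\label{cons}
\partial_te+\operatorname{div}j=0,\qquad |j|\leq e,
\end{equation}
and the momentum $\mathbf P=\int j\,dx$ is conserved. It follows from \eqref{cons} that
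\begin{equation}\label{ext}
\int_{|x-x_0|>R+|t'-t|}e(t',x)\,dx\leq\int_{|x-x_0|>R}e(t,x)\,dx.
\end{equation}

\subsection{Almost periodic solutions}

\begin{lemma}\label{basic}
Let $u$ be almost periodic on $I=(T_-,T_+)$.
\begin{enumerate}
\item[(i)] As $R\to\infty$,
\[
\tau(R):=\sup_{t\in I}\int_{|x-x(t)|>R\lambda(t)}(e+|u|^{p+1})\,dx\to0.
\]
\item[(ii)] There is $\delta_0>0$ such that $t'\in I$ and $\lambda(t')\sim\lambda(t)$ whenever $t\in I$ and $|t'-t|\leq\delta_0\lambda(t)$. The functions \eqref{normal} form a precompact subset of $S([-\delta_0,\delta_0])$.
\item[(iii)] The free wave with data $u[T]$ at time $T$ tends weakly to zero as $T\to T_\pm$. Thus, for $t\in I$ and either sign,
\begin{equation}\label{duh}
u_t(t)-i|\nabla|u(t)=\int_t^{T_\pm}e^{i(t'-t)|\nabla|}F(t')\,dt',
\end{equation}
where the improper integral converges weakly in $L^2$.
\item[(iv)] If $T$ is a finite endpoint of $I$, then $\lambda(t)\to0$ as $t\to T$, and $x(t)$ has a limit point $x_*$ such that $u(t,x)=0$ for $|x-x_*|>|t-T|$.
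\end{enumerate}
\end{lemma}

\begin{proof}
The closure of the data of \eqref{normal} omits $0$, because $E(u)>0$. So (i) and (ii) follow from compactness and continuous dependence. By (ii), $\lambda\to0$ at a finite endpoint.

For (iii), compactness reduces us to pairing two free waves whose Fourier transforms are smooth and supported in annuli, one of them rescaled by $\lambda(T)$ and centered at $(T,x(T))$. The pairing vanishes unless $\lambda(T)\sim1$. In that case $|T|\to\infty$, and the pairing tends to zero by dispersion.

For (iv), let $t_n\to T$ and $\epsilon>0$. By \eqref{ext}, the energy at time $t$ in $\{|x-x(t_n)|>|t-t_n|+\epsilon\}$ is at most $\tau(\epsilon/\lambda(t_n))$, which tends to $0$. Since $E(u)>0$, the sequence $x(t_n)$ is bounded, and any of its limit points has the stated property.
\end{proof}

In case (iv) we call $(T,x_*)$ a {\it blow-up point}. We extend $u$ by zero for $t\notin I$. The extension solves the equation away from the blow-up points, of which there are at most two.

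\section{Energy flux and subluminality}\label{s3}

In Sections \ref{s3}--\ref{s5}, $u$ is a fixed almost periodic solution.

\begin{lemma}[Energy flux]\label{flux}
For every $x\in\R^d$ and almost every $t\in\R$,
\[
\int_{\R^d}|u(t+|y-x|,y)|^{p+1}\,dy\lesssim1.
\]
\end{lemma}

\begin{proof}
Let $[t_1,t_2]\subset I$ and $g(y)=\max(t_1,\min(t+|y-x|,t_2))$. Then $|\nabla g|\leq1$, and $g=t_2$ for large $y$. By \eqref{cons}, for almost every small $\epsilon$,
\[
E(u)=\int(e-j\cdot\nabla g)(g(y)+\epsilon,y)\,dy\geq\frac12\int\big|\nabla_y[u(g(y)+\epsilon,y)]\big|^2dy.
\]
Apply the Sobolev inequality on $\R^d$ and let $[t_1,t_2]$ exhaust $I$.
\end{proof}

Set $v=\mathbf P/E(u)$. For a unit vector $\omega$, writing $\nabla_\perp$ for the gradient orthogonal to $\omega$,
\[
E(u)-\mathbf P\cdot\omega=\int\tfrac12|u_t+\omega\cdot\nabla u|^2+\tfrac12|\nabla_\perp u|^2+W(u)\,dx.
\]
This vanishes only if $u[t]=0$, so $|v|<1$.

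\begin{lemma}[Motion of the center]\label{center}
Let $t,t'\in I$ and $\Lambda=\lambda(t)+\lambda(t')$. Let $\Theta$ be a nonincreasing function such that $\int_{|x-x(s)|>r}e(s,x)\,dx\leq\Theta(r)$ for $s\in\{t,t'\}$ and $r>0$. Then
\[
|x(t')-x(t)-v(t'-t)|\lesssim\Lambda+\int_0^{|t'-t|}\Theta(r)\,dr.
\]
\end{lemma}

\begin{proof}
Put $T=|t'-t|$ and choose $K$ with $\tau(K)<E(u)/3$. At time $t'$, the ball of radius $K\lambda(t)+T$ about $x(t)$ and the ball of radius $K\lambda(t')$ about $x(t')$ each carry more than half of the energy. Hence $|x(t')-x(t)|\leq T+K\Lambda$, and we may assume $T\geq\Lambda$.

Let $R=(K+2)T$, and put
\[
\Phi(x)=(x-x(t))\phi\big((x-x(t))/R\big),\qquad X(s)=\int\Phi(x)e(s,x)\,dx.
\]
By \eqref{cons} and \eqref{ext}, $X'=\mathbf P+O(\Theta(T))$ between $t$ and $t'$. For $s\in\{t,t'\}$ we have $\Phi(x(s))=x(s)-x(t)$ and
\[
|X(s)-E(u)\Phi(x(s))|\lesssim\int\min(|x-x(s)|,R)\,e(s,x)\,dx\leq\int_0^R\Theta\lesssim\int_0^T\Theta.
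\]
The lemma follows.
\end{proof}

Taking $\Theta(r)=\tau(r/\Lambda)$ and using $\tau(R)\to0$, we obtain the following.

\begin{proposition}[Subluminality]\label{sub}
With $\theta=\frac{1+|v|}2<1$,
\[
|x(t')-x(t)|\leq\theta|t'-t|+C(\lambda(t)+\lambda(t'))\qquad\textrm{for all }t,t'\in I.
\]
\end{proposition}

We will use this through the {\it local scale}
\[
\ell(z)=\inf_{t\in I}\big(\lambda(t)+|z-(t,x(t))|\big),\qquad z\in\R^{1+d}.
\]
This function is $1$-Lipschitz and vanishes at the blow-up points. Lemma \ref{basic}(ii) gives $\lambda(t)\lesssim\lambda(t')+|t-t'|$, and with Proposition \ref{sub} this yields
\begin{equation}\label{ell}
\ell(t,x)\leq\lambda(t)+|x-x(t)|\lesssim\ell(t,x)\qquad(t\in I).
\end{equation}
Proposition \ref{sub} also gives $|x-x'|\leq\theta|t-t'|+C(\ell(z)+\ell(z'))$ for any two points $z,z'$. In particular,
\begin{equation}\label{null}
|x-x'|=|t-t'|\quad\Longrightarrow\quad|t-t'|\leq C_1(\ell(z)+\ell(z')).
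\end{equation}

To {\it normalize at} a point $z_0$ with $\ell(z_0)>0$ is to replace $u$ by
\[
\ell(z_0)^{(d-2)/2}u(z_0+\ell(z_0)\,\cdot\,).
\]
After this $z_0=0$ and $\ell(0)=1$, and none of the constants above has changed.

\begin{lemma}[Escape of light rays]\label{escape}
There is $c_0>0$ such that the following holds after normalizing at any point. For each unit vector $\omega$, the inequality $\ell(t,t\omega)\geq c_0(1+|t|)$ holds either for all $t\geq0$ or for all $t\leq0$.
\end{lemma}

\begin{proof}
Let $c_0\leq\frac14$, and suppose that the inequality fails at $t_-\leq0$ and at $t_+\geq0$. Since $\ell(t,t\omega)\geq1-\sqrt2|t|$, we have $|t_\pm|\geq\frac13$. So $\ell(t_\pm,t_\pm\omega)\leq4c_0|t_\pm|$, and \eqref{null} gives $t_+-t_-\leq4c_0C_1(t_+-t_-)$. This is false for small $c_0$.
\end{proof}

Let $Q(z_0,\delta)=\{|t-t_0|<\delta\ell(z_0),\ |x-x_0|<\delta\ell(z_0)\}$. After normalizing at $z_0$ we write $Q_\delta$ for this cylinder.

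\begin{lemma}\label{small}
For small $\delta$, each $Q(z_0,\delta)$ either lies in $I\times\R^d$ or misses the support of $u$. Moreover, $\sup_{z_0}\|u\|_{S(Q(z_0,\delta))}\to0$ as $\delta\to0$.
\end{lemma}

\begin{proof}
If the first statement fails, Lemma \ref{basic}(iv) places $z_0$ within $C\delta\ell(z_0)$ of a blow-up point. This is impossible for small $\delta$, as $\ell$ is $1$-Lipschitz and vanishes there.

For the second statement let $t_0\in I$ and let $R$ be large. If $\ell(z_0)>R\lambda(t_0)$, the ball of radius $\ell(z_0)/4$ about $x_0$ lies in $\{|x-x(t_0)|>R\lambda(t_0)/2\}$. Cut off the data to this ball. The small data theory and finite speed of propagation give $\|u\|_{S(Q(z_0,1/20))}=o_{R\to\infty}(1)$. If $\ell(z_0)\leq R\lambda(t_0)$, the norm is small for $\delta\leq\delta(R)$, by Lemma \ref{basic}(ii).
\end{proof}

\section{Improved regularity}\label{s4}

The goal of this section is to show that $u$ is better than $\dot H^1$ on the scale $\ell$. We fix $\delta\leq\frac1{100}$ so small that Lemma \ref{small} applies to $10\delta$, with an $S$ norm that is small in terms of $d,m,A$. We also set $\kappa=c_0/16$.

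\begin{theorem}\label{reg}
There is $s_0>\frac{d-2}2$ such that, after normalizing at any point of $I\times\R^d$,
\[
\|\partial u(0)\|_{H^{s_0}(B_\kappa)}\lesssim1.
\]
Consequently, for $z=(t,x)\in I\times\R^d$,
\begin{equation}\label{pointwise}
|Df(u(z))|\lesssim|u(z)|^{p-1}\lesssim\ell(z)^{-2},\qquad\|\partial u(t)\|_{L^d(x+B_{\kappa\ell(z)})}\lesssim\ell(z)^{1-d/2}.
\end{equation}
\end{theorem}

The estimates below hold uniformly in the point of normalization. By a covering argument, they therefore extend from $Q_\delta$ or $B_\kappa$ to any fixed bounded set on which $\ell\gtrsim1$. We use this without comment.

\subsection{A first gain}
For $0<\eta\leq2\delta$ put
\[
a(\eta)=\sup_{z_0}\ \sup_{|h|\leq\eta\ell(z_0)}\|\Delta_hu\|_{S(Q(z_0,\delta))}.
\]
This is bounded, by Lemma \ref{small}.

\begin{lemma}\label{gain}
There is $\epsilon\in(0,1)$ such that $a(\eta)\lesssim\eta^\epsilon$.
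\end{lemma}

\begin{proof}
Normalize at $z_0$. We may assume $Q_{10\delta}\subset I\times\R^d$. Let $V$ be the free wave with $V[2\delta]=u[2\delta]$. By Lemma \ref{basic}(iii),
\[
P_MV(t)=\int_{2\delta}^{T_+}P_M\frac{\sin((t-t')|\nabla|)}{|\nabla|}F(t')\,dt'.
\]
By stationary phase, the kernel of $P_M\sin(t|\nabla|)/|\nabla|$ is bounded for every $N$ by
\[
C_NM^{d-1}\jp{Mt}^{-\frac{d-1}2}\jp{M(|t|-|y|)}^{-N}.
\]
For $M\geq1$ and $|t|\geq\delta$ this is $\lesssim M^{\frac{d-1}2}\jp y^{-\frac{d-1}2}\jp{M(|t|-|y|)}^{-2}$. Hence, for $|t|\leq\delta$,
\[
|P_MV(t,x)|\lesssim M^{\frac{d-1}2}\iint\frac{|F(t+\sigma+|y|,x+y)|}{\jp{M\sigma}^2\jp y^{(d-1)/2}}\,dy\,d\sigma\lesssim M^{\frac{d-3}2}.
\]
In the last step we used H\"older's inequality in $y$, Lemma \ref{flux}, and the fact that $\jp y^{-(d-1)/2}\in L^{p+1}(\R^d)$.

Choose $\epsilon$ so small that \eqref{str2} applies with $q=(1-2\epsilon)p$ and $r=2q$. On the interval $[-\delta,\delta]$ we get
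\[
\|P_MV\|_S\leq\|P_MV\|_{L^\infty_{t,x}}^{2\epsilon}\|P_MV\|_{L^q_tL^{2q}_x}^{1-2\epsilon}\lesssim M^{\epsilon(d-3)-\epsilon(d-2)}=M^{-\epsilon},
\]
and so $\|\Delta_hV\|_{S([-\delta,\delta])}\lesssim|h|^\epsilon$. By \eqref{str} and finite speed of propagation, for $|h|\leq\delta$,
\[
\|\Delta_h(u-V)\|_{S(Q_\delta)}\leq C(d,m,A)\|u\|_{S(Q_{5\delta})}^{p-1}\|\Delta_hu\|_{S(Q_{4\delta})}.
\]
The set $Q_{4\delta}$ is covered by $C(d)$ cylinders $Q(z,\delta)$ with $\ell(z)\geq\frac12$. By the choice of $\delta$, we obtain $a(\eta)\leq C\eta^\epsilon+\frac14a(2\eta)$ for $\eta\leq\delta$. Iterating this proves the lemma.
\end{proof}

\subsection{The two-sided Duhamel estimate}
For $\ell(z)>0$, let $N_\sigma(z)$ be the value of $\|F\|_{L^1_tH^\sigma_x(Q_\delta)}$ after normalizing at $z$.

\begin{proposition}\label{two}
Let $0\leq s<\sigma\leq2$. After normalizing at any point of $I\times\R^d$,
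\[
\|\partial u(0)\|_{H^s(B_\kappa)}\lesssim\sup_{\ell(z)\geq\kappa}N_\sigma(z)+\int_{\R^{1+d}}\jp z^{-d}|F(z)|\,dz.
\]
The last integral is $O(1)$.
\end{proposition}

\begin{proof}
Fix a finite smooth partition of unity $\{\Gamma_i\}$ on the unit sphere, with $\Gamma_i$ supported within distance $\kappa$ of a unit vector $\omega_i$. Let $I_i$ be the intersection of $I$ with the half-line that Lemma \ref{escape} assigns to $\omega_i$. We apply \eqref{duh} to the $i$th angular piece in that time direction. Then each component of $P_M\partial u(0)$ is the real part of
\[
\sum_i\int_{I_i}b_i(D)P_Me^{it|\nabla|}F(t)\,dt,
\]
where the Fourier multiplier $b_i$ is smooth, homogeneous of degree zero, and supported where $\xi/|\xi|\in\supp\Gamma_i$. Split $F=\chi_iF+(1-\chi_i)F$, with
\[
\chi_i(t,y)=\phi\Big(\frac{y-t\omega_i}{4\kappa\jp t}\Big).
\]

Let $|x|\leq\kappa$ and $z=(t,y)\in\supp(1-\chi_i)$. On the support of $b_i$, the $\xi$-gradient of the phase $(x-y)\cdot\xi+t|\xi|$ has length at least $\frac12|y-t\omega_i|\gtrsim\jp z$. Integration by parts bounds the kernel by $C_NM^d(1+M\jp z)^{-N}$.

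On the support of $\chi_i$, for $t\in I_i$, we have $8\kappa\jp t\leq\ell\lesssim\jp t$. The part where $\jp t\sim2^k$ is thus covered by $O(1)$ cylinders $Q(z,\delta/2)$ with $\kappa\leq\ell(z)\sim2^k$. The $L^1_tL^2_x$ norm of $F$ is scale invariant. So, writing $N^*$ for the supremum in the statement,
\[
\int_{I_i}\|P_M(\chi_iF)(t)\|_{L^2}\,dt\lesssim N^*\sum_{k\geq0}\min(1,(2^kM)^{-\sigma}).
\]
Using Bernstein's inequality when $M\leq1$, we arrive at
\begin{align*}
\|P_M\partial u(0)\|_{L^2(B_\kappa)}&\lesssim N^*\min(1,M^{d/2})\sum_{k\geq0}\min(1,(2^kM)^{-\sigma})\\
&\qquad+\int\frac{M^d|F(z)|}{(1+M\jp z)^N}\,dz.
\end{align*}
The same argument applies to spatial derivatives, each costing a factor $M$. By interpolation the $H^s(B_\kappa)$ norm obeys this bound multiplied by $\jp M^s$. Summing over $M$ gives the estimate.

Finally, $u\in L^\infty_tL^{p+1}_x$ gives $\int_{|z|\leq R}|F|\lesssim R^{d/2}$, which proves the last assertion.
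\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
Let $(R_s)$ be the statement that $\|\partial u(0)\|_{H^s(B_\kappa)}\lesssim1$ after normalizing at any point of $I\times\R^d$. By Proposition \ref{two}, it holds as soon as $N_\sigma$ is bounded for some $\sigma\in(s,2]$. All norms below are local norms after normalization.

{\it Step 1: $(R_s)$ holds for all $s<1$.} By Lemma \ref{gain} and Bernstein's inequality, $u$ is bounded in $L^p_tL^r_x$ for some $r>2p$. Define $r_1\in(2,2p)$ and $\vartheta\in(0,1)$ by
\[
\frac1{r_1}=\frac12-\frac{p-1}r=\frac{1-\vartheta}{2p}+\frac\vartheta2.
\]
Suppose that $a(\eta)\lesssim\eta^s$ for some $s\in(0,1)$. Since $\|\Delta_hu(t)\|_{L^2}\lesssim|h|$,
\[
\|\Delta_hF\|_{L^1_tL^2_x}\lesssim\|\Delta_hu\|_{L^p_tL^{r_1}_x}\lesssim|h|^{s+\vartheta(1-s)}.
\]
So $N_\sigma$ is bounded for $\sigma<s+\vartheta(1-s)$, and $(R_{s'})$ holds for all $s'<s+\vartheta(1-s)$.

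Conversely, $(R_{s'})$ with $s'<1$ implies $a(\eta)\lesssim\eta^{s'}$. To see this, apply \eqref{str} to $\Delta_hu$ on the domain of dependence $\{|t|+|x|<2\delta\}$, and absorb the nonlinear term using the choice of $\delta$. We start from Lemma \ref{gain} and iterate. As $\vartheta$ is fixed, we reach every $s<1$. This proves the theorem for $d=3$.

{\it Step 2: $(R_s)$ holds for all $s<\frac43$ when $d=4,5$.} We now work at fixed time. With $\tilde u=|u|+|u(\cdot+h)|$, \eqref{class} gives
\[
|\Delta_h\nabla F|\lesssim\tilde u^{p-1}|\Delta_h\nabla u|+\tilde u^{p-2}|\Delta_hu||\nabla u|.
\]
By Step 1, $u$ is bounded in $H^{2-}$, where $\pm$ denotes an arbitrarily small change of the exponent. The Sobolev embedding gives
\begin{align*}
d=4:&\quad u\in L^{\infty-},\quad\nabla u\in L^{4-},\quad\|\Delta_h\nabla u\|_{L^{2+}}+\|\Delta_hu\|_{L^{4+}}\lesssim|h|^{1-},\\
d=5:&\quad u\in L^{10-},\quad\nabla u\in L^{\frac{10}3-},\quad\|\Delta_h\nabla u\|_{L^{\frac{30}{11}+}}+\|\Delta_hu\|_{L^{6+}}\lesssim|h|^{\frac13-}.
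\end{align*}
In both cases H\"older's inequality yields $\|\Delta_h\nabla F\|_{L^2}\lesssim|h|^{\frac13-}$. So $N_\sigma$ is bounded for $\sigma<\frac43$. This proves the theorem for $d=4$.

{\it Step 3: $d=5$.} Now $u\in H^{\frac73-}$, so $u\in L^{30-}$, $\nabla u\in L^{\frac{30}7-}$ and $\nabla^2u\in L^{\frac{30}{13}-}$. Therefore
\[
|\nabla^2F|\lesssim|u|^{4/3}|\nabla^2u|+|u|^{1/3}|\nabla u|^2
\]
is bounded in $L^{\frac{90}{43}-}$, and hence locally in $L^2$. So $N_2$ is bounded, and $(R_s)$ holds for all $s<2$.

The bounds \eqref{pointwise} follow by the Sobolev embedding and scaling.
\end{proof}

\section{Improved decay}\label{s5}

\begin{theorem}\label{decay}
Suppose that $I=\R$ and $\lambda(t)\leq1$. Then for every $\epsilon'\in(0,1)$,
\begin{align}
\sup_t\int_{|x-x(t)|>R}e(t,x)\,dx&\lesssim_{\epsilon'}R^{-1+\epsilon'}\qquad(R\geq1),\label{tail}\\
|x(t)-x(0)-vt|&\lesssim_{\epsilon'}\jp t^{\epsilon'}.\label{line}
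\end{align}
Moreover, there is $\gamma\in(0,\frac12)$ such that $|Df(u)|\lesssim\ell^{-2-\gamma}$ where $\ell\geq1$.
\end{theorem}

\begin{proof}
Let $\Omega(t,\rho)=\{\rho\leq|x-x(t)|\leq2\rho\}$, and put
\[
\alpha(R)=\sup_{t}\ \sup_{\rho\geq R}\Big(\|\partial u(t)\|_{L^2(\Omega(t,\rho))}+\|u(t)\|_{L^{p+1}(\Omega(t,\rho))}\Big).
\]
This is bounded and nonincreasing, and it tends to zero by Lemma \ref{basic}(i). The supremum of the second term is controlled by that of the first. Indeed, apply the Poincar\'e--Sobolev inequality on each annulus, and telescope the mean values of $u$ over $\Omega(t,2^k\rho)$, which tend to zero.

Let $\rho\geq R$, with $R$ large. By \eqref{ell}, $\Omega(t,\rho)$ is covered by $O(1)$ balls $x_0+B_{\kappa\ell(t,x_0)}$ with $\ell(t,x_0)\sim\rho$. On each we apply Proposition \ref{two} with $s=0$ and $\sigma=\epsilon/2$, where $\epsilon$ comes from Lemma \ref{gain}.

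Consider the first term of that estimate. For large $\ell(z)$, the small data theory gives $\|u\|_{S(Q(z,3\delta))}\lesssim\alpha(\ell(z)/2)$, as in Lemma \ref{small}. Lemma \ref{gain} and H\"older's inequality then give
\[
N_{\epsilon/2}(z)\lesssim\alpha(\ell(z)/2)^{p-1}.
\]
So this term is $O(\alpha(cR)^{p-1})$ for some $c>0$.

In the original variables, the second term is at most a constant times
\[
\rho^{-\frac{d-2}2}\sum_{k\geq0}2^{-k(d-1)}\sup_{t',x'}\int_{|x-x'|\leq2^k\rho}|F(t',x)|\,dx.
\]
By H\"older's inequality on the annuli around $x(t')$, the last integral is
\[
\lesssim1+\sum_{1\leq R'\leq2^k\rho}(R')^{\frac{d-2}2}\alpha(R')^p,
\]
with $R'$ dyadic. Since $\alpha$ is bounded and nonincreasing, the two bounds combine to give
\[
\alpha(R)\lesssim R^{-\frac{d-2}2}+\sum_{1\leq R'\leq R}\Big(\frac{R'}R\Big)^{\frac{d-2}2}\alpha(R')^{p-1}.
\]
Let $0<\beta<\frac12$ and $Y(R)=\sup_{1\leq R'\leq R}(R')^\beta\alpha(R')$. Splitting the sum at a radius $R_1$, we get
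\[
Y(R)\leq C(R_1)+C_\beta\,\alpha(R_1)^{p-2}\,Y(R).
\]
As $p>2$, a large choice of $R_1$ shows that $\alpha(R)\lesssim R^{-\beta}$.

Summing over dyadic annuli gives \eqref{tail}, and Lemma \ref{center} then gives \eqref{line}. Finally, normalize at a point $z$ with $\ell(z)$ large. On $B_\kappa$, $u(0)$ is $O(\ell(z)^{-\beta})$ in $L^{p+1}$ and $O(1)$ in $H^{1+s_0}$, where $1+s_0>\frac d2$. Interpolation gives a negative power of $\ell(z)$ in $L^\infty$, which is the last claim.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

We first state the linear result used in both scenarios. Let
\[
D=\{|x|>|t|\},\qquad\varrho=\sqrt{|x|^2-t^2},\qquad\|w\|_a^2=\int_D(1+\varrho)^{2a-2}|w|^2\,dx\,dt.
\]

\begin{lemma}[Unique continuation from infinity]\label{uc}
Let $w$ and $\Box w$ belong to $L^2_{\rm loc}(D;\R^m)$.
\begin{enumerate}
\item[(i)] Let $0<\gamma<\frac12$ and $0<a<b\leq a+\gamma$, with $2a,2b\notin\Z$. Suppose that $\|w\|_a<\infty$, and that $|\Box w|\leq B\varrho^{-2-\gamma}|w|$ for $\varrho\geq R_0$. Then
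\[
\int_{\varrho\geq2R_0}\varrho^{2b-2}|w-h|^2\,dx\,dt\leq C(a,b,\gamma,B,R_0)\|w\|_a^2
\]
for some $h\in L^2_{\rm loc}(D)$. If $(a,b)$ contains some $\nu\in\frac12\Z$, then $h$ is homogeneous of degree $-\nu-\frac{d-1}2$ in $(t,x)$. Otherwise $h=0$.
\item[(ii)] If $\|w\|_a<\infty$ for all $a$, and $|\Box w|\leq B\varrho^{-2}|w|$ on $D$, then $w=0$ on $D$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{appA}. When $h=0$, part (i) gives $\|w\|_b\lesssim\|w\|_a$, so it can be iterated. To start the iteration we average over the vertex of the cone. Since $\varrho^2\geq|x|(|x|-|t|)$, Fubini's theorem gives
\begin{equation}\label{avg}
\int_0^1\|w(t_0+\cdot\,,\cdot)\|_{1/4}^2\,dt_0\lesssim\int_{|t|\leq|x|+1}\jp x^{-3/4}|w|^2\,dx\,dt.
\end{equation}
For $w\in L^\infty_tL^2_x$, the right side is finite provided that
\begin{equation}\label{start}
\sup_t\int_{R\leq|x|\leq2R,\ |t|\leq|x|+1}|w(t,x)|^2\,dx\lesssim R^{-1/3}\qquad\textrm{for large }R.
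\end{equation}

We apply this to first derivatives $w$ of $u$. Away from the blow-up points $u$ is locally bounded, by Theorem \ref{reg}, and there $\Box w=-Df(u)w$.

\begin{proposition}[Finite time blow-up solution]\label{p1}
There is no almost periodic solution with $I\neq\R$.
\end{proposition}

\begin{proof}
By time reversal, let $(T,x_*)$ be a blow-up point with $T=\sup I$. If there is a second blow-up point, the two are timelike separated, by Proposition \ref{sub}. So we can place the origin in $I\times\R^d$, timelike separated from each blow-up point.

Consider the part of $\{|t|\leq|x|+1\}\cap\supp u$ where $|x|\sim R$ and $R$ is large. By Lemma \ref{basic}(iv), it lies within a bounded distance of the cone $|x-x_*|=T-t$. Since $\ell(T,x_*)=0$, \eqref{null} shows that $\ell\sim R$ there. Its time slices have volume $O(R^{d-1})$, and are covered by $O(1)$ of the balls in \eqref{pointwise}. On each slice we therefore have
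\[
\int|\partial u|^2\,dx\lesssim R^{2-d}R^{(d-1)(1-2/d)}=R^{-1+2/d}\leq R^{-1/3}.
\]
This is \eqref{start} for $w=\partial u$. By \eqref{avg}, after an arbitrarily small translation in time we have $\|w\|_{1/4}<\infty$.

The closure of $D$ contains no blow-up point, so $u$ is bounded on bounded subsets of $D$. On $D\cap\supp u$ we thus have $|Df(u)|\lesssim\jp x^{-2}$ and $\varrho^2\lesssim\jp x$. Hence
\[
|\Box w|\lesssim(1+\varrho)^{-4}|w|\qquad\textrm{on }D.
\]

Suppose that $\|w\|_a<\infty$, and apply Lemma \ref{uc}(i) with $\gamma=\frac14$. Fix $c<1$. For large $R$, $w$ vanishes on $\{|t|\leq c|x|,\ R\leq|x|\leq2R\}$, so the integral of $\varrho^{2b-2}|h|^2$ over this set stays bounded. By homogeneity it is a constant multiple of $R^{2(b-\nu)}$. As $b>\nu$ and $c<1$ is arbitrary, $h=0$.

By iteration $\|w\|_a<\infty$ for every $a$, and Lemma \ref{uc}(ii) gives $\partial u=0$ on $D$. Then $u[0]=0$, a contradiction.
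\end{proof}

\begin{proposition}[Global solution of bounded scale]\label{p2}
There is no almost periodic solution with $I=\R$ and $\lambda(t)\leq1$.
\end{proposition}

\begin{proof}
We may assume $x(0)=0$. Let $w=(\partial_t+v\cdot\nabla)u$.

{\it Step 1: a uniform family of cones.} Let $n\in\Z$ and $r=|x-x(n)|$. If $|t-n|\leq r+1$, then Proposition \ref{sub} gives $|x-x(t)|\geq(1-\theta)r-C$. By \eqref{tail}, the bound \eqref{start} holds around $(n,x(n))$, uniformly in $n$. By \eqref{avg}, we can choose $t_n\in[n,n+1]$ so that, with $z_n=(t_n,x(n))$ and $w_n=w(z_n+\cdot)$,
\begin{equation}\label{unif}
\sup_n\|w_n\|_a<\infty
\end{equation}
for $a=\frac14$. Here almost every $t_0\in[0,1]$ is an admissible choice for $n=0$. By Theorem \ref{decay}, $|\Box w_n|\leq B\varrho^{-2-\gamma}|w_n|$ on $D\cap\{|x|\geq R_0\}$, with $B$ and $R_0$ independent of $n$.

{\it Step 2: there is no homogeneous term.} Suppose that \eqref{unif} holds for some $a$, and apply Lemma \ref{uc}(i) to each $w_n$. We claim that the resulting functions $h_n$ vanish. We may assume that they are homogeneous of degree $-k$, where $k=\nu+\frac{d-1}2$ and $a<\nu<b$. Fix $\zeta\in C_c^\infty(D)$ and put
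\[
G_R(z)=\int w(z+Rz')\zeta(z')\,dz'.
\]
If $R$ is large and $|z-z_n|/R$ is small, the lemma and the Cauchy--Schwarz inequality give
\begin{equation}\label{GR}
R^kG_R(z)=\int h_n(z')\,\zeta\Big(z'-\frac{z-z_n}R\Big)\,dz'+O(R^{\nu-b}),
\end{equation}
uniformly in $n$. Taking $z=0$ and letting $R\to\infty$, we see that $\int h_n\zeta$ does not depend on $n$. So $h_n=h$ for all $n$.

By \eqref{line}, for $0\leq t\leq R^{k+1}$ the point $(t,vt)$ is within $O(R^{1/2})$ of $z_{\lfloor t\rfloor}$. Thus \eqref{GR} shows that $R^kG_R(t,vt)\to\int h\zeta$ as $R\to\infty$, uniformly for these $t$. On the other hand,
\[
G_R(t,vt)=\frac d{dt}\int u\big((t,vt)+Rz'\big)\zeta(z')\,dz',
\]
and the last integral is bounded uniformly in $t$ and $R\geq1$, since $u\in L^\infty_tL^{p+1}_x$. Integrating over $[0,R^{k+1}]$ gives $R\,(\int h\zeta+o(1))=O(1)$. Hence $h=0$, and \eqref{unif} holds with $b$ in place of $a$.

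{\it Step 3: conclusion.} By iteration, $\|w_0\|_a<\infty$ for all $a$. Since $u$ is locally bounded, $|\Box w_0|\lesssim\varrho^{-2}|w_0|$ on all of $D$. Lemma \ref{uc}(ii) shows that $w=0$ on $(t_0,0)+D$. As this holds for almost every $t_0\in[0,1]$, $w$ vanishes for $0<t<1$.

For those times $u(t,x)=U(x-vt)$, where $U\in\dot H^1\cap L^\infty_{\rm loc}$ and
\[
-\Delta U+(v\cdot\nabla)^2U+f(U)=0.
\]
Since $|v|<1$, a linear change of variables turns this into $-\Delta\tilde U+f(\tilde U)=0$, and $\tilde U\in H^2_{\rm loc}$. Multiply by $\phi(x/R)\,x\cdot\nabla\tilde U$, integrate, and let $R\to\infty$. This gives Derrick's identity
\[
\frac{d-2}2\int|\nabla\tilde U|^2\,dx+d\int W(\tilde U)\,dx=0.
\]
As $W\geq0$, we get $\tilde U=0$. So $u=0$, a contradiction.
\end{proof}

Theorem \ref{main} follows from Theorem \ref{reduction} and Propositions \ref{p1} and \ref{p2}.

\begin{proof}[Proof of Corollary \ref{cor}]
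Write $W=W_1+W_2$, where
\[
W_1(a)=(1-\phi(a))\big(W(a)+C(1+|a|^2)\big).
\]
Then $W_1\in\WW$ for some $A$, while $\nabla W_2$ is globally Lipschitz and vanishes at $0$. The local theory in $H^1\times L^2$ is as before. Let $E_1$ be the energy associated with $W_1$. By Gronwall's inequality, $E_1(u[t])+\|u(t)\|_{L^2}^2$ is bounded on bounded parts of the lifespan. On such a part, $\nabla W_2(u)$ is small in $L^1_tL^2_x$ on all intervals of a fixed short length. Theorem \ref{main} for $W_1$ and stability bound the $S$ norm of $u$ on each of these intervals. So $u$ cannot blow up in finite time.
\end{proof}

\appendix

\section{Proof of Lemma \ref{uc}}\label{appA}

On $D$ we use the coordinates $t=e^s\sinh y$ and $x=e^s\cosh y\,\omega$, with $s,y\in\R$ and $|\omega|=1$. Thus $\varrho=e^s$. Put
\[
\psi=|x|^{\frac{d-1}2}w,\qquad g=-\varrho^2|x|^{\frac{d-1}2}\Box w.
\]
Then $|\psi|^2\,ds\,dy\,d\omega=\varrho^{-2}|w|^2\,dx\,dt$. With $r=|x|$ we have $\partial_r^2-\partial_t^2=\varrho^{-2}(\partial_s^2-\partial_y^2)$, and so
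\[
(\partial_s^2+\LL)\psi=g,\qquad\LL=-\partial_y^2-\frac{-\Delta_\omega+\frac14(d-1)(d-3)}{\cosh^2y}.
\]
On spherical harmonics of degree $n$, $\LL$ is the P\"oschl--Teller operator
\[
-\partial_y^2-\frac{\mu(\mu+1)}{\cosh^2y},\qquad\mu=n+\frac{d-3}2.
\]
This is self-adjoint on $L^2(\R)$ with domain $H^2(\R)$. Its spectrum consists of $[0,\infty)$ and the eigenvalues $-(\mu-k)^2$, for integers $0\leq k<\mu$; see \cite[\S23]{LL}. The direct sum $\LL$ is therefore self-adjoint on $L^2(dy\,d\omega)$, with spectrum contained in
\[
[0,\infty)\cup\{-\nu^2:\ \nu\in\tfrac12\Z\}.
\]

Let $a>0$ with $d_a:=\dist(a,\frac12\Z)>0$, and let $\xi\in\R$. Every point of the spectrum has the form $k^2$ with $k\in\R\cup\frac i2\Z$. Both factors of
\[
(\xi+ia)^2-k^2=(\xi+ia-k)(\xi+ia+k)
\]
have modulus at least $d_a$, and one of them has modulus at least $|\xi+ia|$. Hence
\begin{equation}\label{res}
\big\|(\LL-(\xi+ia)^2)^{-1}\big\|\leq\frac1{d_a|\xi+ia|}.
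\end{equation}
Write $\|\cdot\|$ also for the norm of $L^2(ds\,dy\,d\omega)$. Expand in spherical harmonics and take the Fourier transform in $s$. By \eqref{res}, if $e^{as}g_0,e^{as}g_1\in L^2$, then
\begin{equation}\label{model}
(\partial_s^2+\LL)\Psi=g_0+\partial_sg_1
\end{equation}
has exactly one distributional solution $\Psi=\Psi_a$ with $e^{as}\Psi_a\in L^2$, and
\begin{equation}\label{carl}
\|e^{as}\Psi_a\|\leq d_a^{-1}\big(a^{-1}\|e^{as}g_0\|+\|e^{as}g_1\|\big).
\end{equation}
If $\chi=\chi(s)$ is smooth, $\chi\psi$ solves \eqref{model} with
\[
g_0=\chi g-\chi''\psi,\qquad g_1=2\chi'\psi.
\]

\begin{proof}[Proof of (i)]
Let $\chi=0$ for $\varrho\leq R_0$ and $\chi=1$ for $\varrho\geq2R_0$. Then $\chi\psi=\Psi_a$. On the support of $\chi$ we have $|g|\leq Be^{-\gamma s}|\psi|$. So $e^{cs}g_0$ and $e^{cs}g_1$ are $O(\|w\|_a)$ in $L^2$ for $a\leq c\leq b$, and \eqref{carl} gives $\|e^{bs}\Psi_b\|\lesssim\|w\|_a$. It remains to compute $\Psi_a-\Psi_b$.

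The interval $(a,b)$ contains at most one $\nu\in\frac12\Z$. Let $\Pi$ be the spectral projection of $\LL$ onto $\{-\nu^2\}$, with $\Pi=0$ if there is no such $\nu$. On the range of $1-\Pi$, the resolvent $(\LL-\zeta^2)^{-1}$ is holomorphic and $O(|\zeta|^{-1})$ in the strip $a\leq\operatorname{Im}\zeta\leq b$. The Paley--Wiener theorem for a strip gives $(1-\Pi)\Psi_a=(1-\Pi)\Psi_b$.

Thus $\Psi_a-\Psi_b$ takes values in the range of $\Pi$ and solves $\Psi_{ss}=\nu^2\Psi$. It is square integrable on $\{s>0\}$, so it equals $e^{-\nu s}Y(y,\omega)$ with $Y\in L^2$. We take $h=|x|^{-(d-1)/2}\varrho^{-\nu}Y$.
\end{proof}

\begin{proof}[Proof of (ii)]
Fix $s_1\in\R$, and let $\chi=0$ for $s\leq s_1-1$ and $\chi=1$ for $s\geq s_1$. Now $|g|\leq B|\psi|$. For $a\in\frac14+\Z$ with $a>8B+1$, \eqref{carl} gives
\[
\|e^{as}\chi\psi\|\leq\tfrac12\|e^{as}\chi\psi\|+Ce^{as_1},
\]
with $C$ independent of $a$. The left side is finite, so $\|e^{a(s-s_1)}\chi\psi\|\leq2C$. Letting $a\to\infty$ shows that $\psi=0$ for $s>s_1$, and $s_1$ is arbitrary.
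\end{proof}

\section{Proof of Theorem \ref{reduction}}\label{appB}

The argument is that of \cite{KM}, with the potential allowed to vary. We use the profile decomposition of Bahouri and G\'erard \cite{BG}, extended to higher dimensions by Bulut \cite{B1}. Its proof is the same for vector valued functions.

\begin{proposition}[Profile decomposition \cite{BG,B1}]
Let $V_n$ be free waves with data bounded in $\HH$. After passing to a subsequence, there are free waves $V^j$, scales $\lambda_n^j>0$ and points $z_n^j=(t_n^j,x_n^j)$ with the following properties. For every $J$,
\[
V_n=\sum_{j\leq J}T_n^jV^j+w_n^J,\qquad T_n^jV(z)=(\lambda_n^j)^{-\frac{d-2}2}V\Big(\frac{z-z_n^j}{\lambda_n^j}\Big),
\]
and
\begin{gather*}
\frac{\lambda_n^j}{\lambda_n^k}+\frac{\lambda_n^k}{\lambda_n^j}+\frac{|z_n^j-z_n^k|}{\lambda_n^j}\to\infty\qquad(j\neq k),\\
\|V_n[0]\|_\HH^2=\sum_{j\leq J}\|V^j[0]\|_\HH^2+\|w_n^J[0]\|_\HH^2+o(1),\\
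\lim_{J\to\infty}\limsup_{n\to\infty}\|w_n^J\|_{S(\R)\cap L^\infty_tL^{p+1}_x}=0.
\end{gather*}
\end{proposition}

Let $L(E)$ be the supremum of the $S$ norms of all solutions with $W\in\WW$ and energy at most $E$. Let $E_c=\sup\{E:L(E)<\infty\}$. This is positive, by the small data theory and $W\geq0$. Assume that Theorem \ref{main} fails, so that $E_c<\infty$.

\begin{lemma}\label{PS}
Let $u_n$ be solutions on $I_n\ni0$ with potentials $W_n\in\WW$ and $\limsup E(u_n)\leq E_c$. Suppose that their $S$ norms on $I_n\cap\{t\geq0\}$ and on $I_n\cap\{t\leq0\}$ both tend to infinity, or are infinite. Then, after rescaling and translating in space, a subsequence of $u_n[0]$ converges in $\HH$.
\end{lemma}

\begin{proof}
Decompose the free waves with data $u_n[0]$. We may assume that $W_n^{\lambda_n^j}\to W^j$ in $\WW$, and that $s_n^j=-t_n^j/\lambda_n^j$ either is identically zero or tends to $\pm\infty$. Let $U^j$ be the maximal solution with potential $W^j$ such that $\|U^j[s_n^j]-V^j[s_n^j]\|_\HH\to0$. Let $E^j$ be its energy.

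Uniformly in $W\in\WW$, for $k=0,1$,
\begin{equation}\label{alg}
\Big|D^kW\Big(\sum_{j\leq J}a_j\Big)-\sum_{j\leq J}D^kW(a_j)\Big|\lesssim_J\sum_{i\neq j}|a_i||a_j|^{p-k}.
\end{equation}
At time zero, the profiles with $|s_n^j|\to\infty$ tend to zero in $L^{p+1}$, and the others separate in scale or position. So \eqref{alg} with $k=0$ shows that the potential energy decouples, and
\begin{equation}\label{dec}
\sum_{j\leq J}E^j+\frac12\limsup_{n\to\infty}\|w_n^J[0]\|_\HH^2\leq E_c+o_{J\to\infty}(1).
\end{equation}

Suppose that $E^j<E_c$ for all $j$. Then every $U^j$ lies in $S(\R)$. By the small data theory and $p>2$, $\sum_j\|U^j\|_{S(\R)}^p<\infty$. Put $u_n^J=\sum_{j\leq J}T_n^jU^j+w_n^J$. Orthogonality of the parameters gives $|T_n^iU^i||T_n^jU^j|^{p-1}\to0$ in $L^1_tL^2_x$ for $i\neq j$. Hence $\limsup_n\|u_n^J\|_{S(\R)}$ is bounded uniformly in $J$. Using also \eqref{alg} with $k=1$, the convergence $\nabla W_n^{\lambda_n^j}(U^j)\to\nabla W^j(U^j)$ in $L^1_tL^2_x$, and the smallness of $w_n^J$, we get
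\[
\lim_{J\to\infty}\limsup_{n\to\infty}\|\Box u_n^J+\nabla W_n(u_n^J)\|_{L^1_tL^2_x}=0.
\]
Since $u_n^J[0]-u_n[0]\to0$ in $\HH$, stability bounds $\|u_n\|_{S(I_n)}$. This is a contradiction.

So one profile, say the first, has energy $E_c$. By \eqref{dec} the others vanish, and $w_n^1[0]\to0$ in $\HH$. If $s_n^1\to\pm\infty$, the free evolution of $u_n[0]$ has $S$ norm tending to zero on $\{\pm t\geq0\}$, which contradicts the hypothesis by the small data theory. So $s_n^1=0$, and the lemma follows.
\end{proof}

Call a maximal solution, with any potential in $\WW$, a {\it minimal blow-up solution} if its energy is at most $E_c$ and its $S$ norm is infinite in both time directions. In Lemma \ref{PS} we may assume that the rescaled potentials also converge. By stability, the limiting data and potential then give a minimal blow-up solution. The definition of $E_c$ provides a sequence to which the lemma applies, so such solutions exist.

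Every minimal blow-up solution is almost periodic. To see this, choose $x(t)$ so that the integral of $|\partial u(t)|^2$ over $x(t)+B_{\lambda(t)}$ is at least half of its supremum over all centers. Apply Lemma \ref{PS} to any sequence of the functions \eqref{normal}. The limit is nonzero. So the definitions of $\lambda(t)$ and $x(t)$ keep the scalings and translations in the lemma within a compact set.

If some minimal blow-up solution is not global, we are in the first scenario. Suppose then that all of them are global, and let $u$ be one. We claim that $\lambda(t)=o(|t|)$ as $|t|\to\infty$. If not, there are $|t_n|\to\infty$ with $t_n/\lambda(t_n)$ bounded. A subsequence of the functions \eqref{normal} with $t=t_n$ converges to a minimal blow-up solution. This limit is global, so the convergence in $\HH$ is uniform on bounded time intervals. But the scale of the $n$th function at the time $-t_n/\lambda(t_n)$ is $\lambda(0)/\lambda(t_n)\to0$, which contradicts the continuity and positivity of the scale.

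We can therefore choose $t_n$ maximizing $\lambda(t)-|t|/n$. Then $\lambda(t)\leq\lambda(t_n)+|t-t_n|/n$ for all $t$. So the function \eqref{normal} with $t=t_n$ has scale at most $1+|t'|/n$ at time $t'$. A subsequential limit is a global minimal blow-up solution with $\lambda\leq1$. This is the second scenario. \qed

\begin{thebibliography}{99}
\bibitem{ASS} S. Alexakis, V. Schlue and A. Shao, \textit{Unique continuation from infinity for linear waves.} Adv. Math. 286 (2016), 481--544.
\bibitem{AS} S. Alexakis and A. Shao, \textit{Global uniqueness theorems for linear and nonlinear waves.} J. Funct. Anal. 269 (2015), 3458--3499.
\bibitem{BG} H. Bahouri and P. G\'erard, \textit{High frequency approximation of solutions to critical nonlinear wave equations.} Amer. J. Math. 121 (1999), 131--175.
\bibitem{BS} H. Bahouri and J. Shatah, \textit{Decay estimates for the critical semilinear wave equation.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 15 (1998), 783--789.
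\bibitem{BVW} D. Baskin, A. Vasy and J. Wunsch, \textit{Asymptotics of radiation fields in asymptotically Minkowski space.} Amer. J. Math. 137 (2015), 1293--1364.
\bibitem{B1} A. Bulut, \textit{Maximizers for the Strichartz inequalities for the wave equation.} Differential Integral Equations 23 (2010), 1035--1072.
\bibitem{B2} A. Bulut, \textit{The defocusing energy-supercritical cubic nonlinear wave equation in dimension five.} Trans. Amer. Math. Soc. 367 (2015), 6017--6061.
\bibitem{CIP} M. Cadiot, A. D. Ionescu and S. Palasek, \textit{Finite-time blow-up for the real-valued defocusing energy-supercritical NLW.} Preprint (2026), arXiv:2610.06678.
\bibitem{Co} S. Coleman, \textit{Q-balls.} Nuclear Phys. B 262 (1985), 263--283.
\bibitem{De} G. H. Derrick, \textit{Comments on nonlinear wave equations as models for elementary particles.} J. Math. Phys. 5 (1964), 1252--1254.
\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, \textit{Solutions of the focusing nonradial critical wave equation with the compactness property.} Ann. Sc. Norm. Super. Pisa Cl. Sci. 15 (2016), 731--808.
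\bibitem{En} V. Enss, \textit{Asymptotic completeness for quantum mechanical potential scattering. I.} Comm. Math. Phys. 61 (1978), 285--291.
\bibitem{GV} J. Ginibre and G. Velo, \textit{Generalized Strichartz inequalities for the wave equation.} J. Funct. Anal. 133 (1995), 50--68.
\bibitem{Gr1} M. Grillakis, \textit{Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity.} Ann. of Math. 132 (1990), 485--509.
\bibitem{Gr2} M. Grillakis, \textit{Regularity for the wave equation with a critical nonlinearity.} Comm. Pure Appl. Math. 45 (1992), 749--774.
\bibitem{Ka} L. Kapitanski, \textit{Global and unique weak solutions of nonlinear wave equations.} Math. Res. Lett. 1 (1994), 211--223.
\bibitem{KT} M. Keel and T. Tao, \textit{Endpoint Strichartz estimates.} Amer. J. Math. 120 (1998), 955--980.
\bibitem{KM} C. Kenig and F. Merle, \textit{Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation.} Acta Math. 201 (2008), 147--212.
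\bibitem{KV} R. Killip and M. Visan, \textit{The defocusing energy-supercritical nonlinear wave equation in three space dimensions.} Trans. Amer. Math. Soc. 363 (2011), 3893--3934.
\bibitem{LL} L. D. Landau and E. M. Lifshitz, Quantum Mechanics: Non-relativistic Theory. Third edition, Pergamon Press, 1977.
\bibitem{Mo} C. Morawetz, \textit{Time decay for the nonlinear Klein--Gordon equation.} Proc. Roy. Soc. London Ser. A 306 (1968), 291--296.
\bibitem{Na} K. Nakanishi, \textit{Scattering theory for the nonlinear Klein--Gordon equation with Sobolev critical power.} Internat. Math. Res. Notices 1999, no. 1, 31--60.
\bibitem{Ra} J. Rauch, \textit{I. The $u^5$ Klein--Gordon equation. II. Anomalous singularities for semilinear wave equations.} Res. Notes in Math. 53, Pitman, 1981, 335--364.
\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, \textit{On blow-up for the supercritical defocusing nonlinear scalar wave equation.} Preprint (2026), arXiv:2610.19757.
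\bibitem{SS1} J. Shatah and M. Struwe, \textit{Regularity results for nonlinear wave equations.} Ann. of Math. 138 (1993), 503--518.
\bibitem{SS2} J. Shatah and M. Struwe, \textit{Well-posedness in the energy space for semilinear wave equations with critical growth.} Internat. Math. Res. Notices 1994, no. 7, 303--309.
\bibitem{So} C. Sogge, Lectures on Non-linear Wave Equations. Second edition, International Press, 2008.
\bibitem{St} M. Struwe, \textit{Globally regular solutions to the $u^5$ Klein--Gordon equation.} Ann. Scuola Norm. Sup. Pisa Cl. Sci. 15 (1988), 495--513.
\bibitem{T1} T. Tao, \textit{Spacetime bounds for the energy-critical nonlinear wave equation in three spatial dimensions.} Dyn. Partial Differ. Equ. 3 (2006), 93--110.
\bibitem{T2} T. Tao, \textit{Finite-time blowup for a supercritical defocusing nonlinear wave system.} Anal. PDE 9 (2016), 1999--2030.
\end{thebibliography}

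\end{document}
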